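\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
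\newcommand{\Lam}{\Lambda}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{center}
{\huge\bf Brownian Motion for Coupled

\bigskip

Wave-Particle Equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
We consider the translation invariant Hamiltonian system of a scalar wave field
in $\R^3$ and an extended relativistic particle. A thermal field of positive
temperature is added to an arbitrary initial state of finite energy. We prove
that the system returns to equilibrium, and that the diffusively rescaled
trajectory of the particle converges to a Brownian motion with a finite and
positive diffusion constant. The mass, the coupling strength and the temperature
are arbitrary and fixed. The charge density is assumed to be piecewise smooth
but not infinitely differentiable; neither the Wiener condition nor neutrality
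is required. The proof combines the strong Huygens principle, exact
controllability of the linearized equation by incoming waves, and Gaussian
integration by parts.
\end{abstract}

\section{Introduction}

A charged particle exchanges energy and momentum with the surrounding field.
Which law of motion does this exchange produce in the long run? We study this
question for the scalar model
\begin{equation}\label{sys}
\begin{aligned}
\dot\psi(x,t)&=\pi(x,t), &\qquad \dot\pi(x,t)&=\Delta\psi(x,t)-\rho(x-q(t)),
\qquad x\in\R^3,\\
\dot q(t)&=v(t):=\frac{p(t)}{\sqrt{1+p^2(t)}}, &
\dot p(t)&=\int\psi(x,t)\na\rho(x-q(t))\,dx,
\end{aligned}
\end{equation}
whose Hamilton functional is
\[
\mathcal H=\frac12\int\big(|\pi|^2+|\na\psi|^2\big)dx
+\int\psi(x)\rho(x-q)\,dx+\sqrt{1+p^2}.
\]
Any other positive mass reduces to mass one by scaling. The system has solitons
of every velocity $|v|<1$. Imaykin, Komech and Vainberg \cite{IKV} proved that a
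solution starting near a soliton splits into a soliton and a free wave, and that
\begin{equation}\label{inertia}
\dot q(t)\to v_\pm,\qquad q(t)\sim v_\pm t+a_\pm,\qquad t\to\pm\infty .
\end{equation}
They assume the Wiener condition ($\hat\rho(k)\ne0$ for $k\neq0$) and the
vanishing of the moments of $\rho$ of order at most four, and they interpret
(\ref{inertia}) as the law of inertia.

Finite energy corresponds to zero temperature. At a positive temperature
$1/\beta$ every mode of the field is excited. Since the work of Einstein and
Hopf \cite{EH} one expects such a field both to shake the particle and to slow
it down, so that inertial motion gives way to Brownian motion. To prove this is
to derive diffusion from reversible Hamiltonian equations in which only the
initial state is random.

Our main result is such a derivation for (\ref{sys}). Take any state of finite
energy, for instance a soliton, and add a thermal field to it. Then the law of
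$p(t)$ converges in total variation to the Gibbs law
${\rm const}\cdot e^{-\beta\sqrt{1+p^2}}dp$, and
\begin{equation}\label{BM}
\ve\, q(t/\ve^2)\Longrightarrow\sqrt{2D}\,W(t),\qquad\ve\to0 .
\end{equation}
Here $W$ is the standard Brownian motion in $\R^3$, and $D\in(0,\infty)$ depends
only on $\rho$ and $\beta$. No parameter of the system varies with $\ve$, and
none is assumed small or large.

We impose two conditions on the real function $\rho$. The first is the standing
condition of \cite{IKV}:
\begin{equation}\label{ro}
\rho\in H^2(\R^3),\qquad \operatorname{supp}\rho\subset\{|x|<R\},\qquad
\rho(x)=\rho_1(|x|).
\end{equation}
The second replaces the Wiener condition and the moment conditions:
\begin{equation}\label{pw}
\rho_1\ \text{is piecewise smooth},\qquad \rho\notin C^\infty(\R^3).
\end{equation}
Piecewise smooth means that $[0,\infty)$ is a finite union of closed intervals
on each of which $\rho_1$ is $C^\infty$. Condition (\ref{pw}) holds for every
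nonzero piecewise analytic density in the class (\ref{ro}), for example for all
nonzero multiples of $(1-|x|^2)_+^2$, and it defines an $H^2$-dense subset of
this class. The proof does use the singularity of $\rho$, and we leave the case
$\rho\in C_0^\infty$ open, as well as the case of the Maxwell field.

We now compare with earlier work. At zero temperature, the relaxation of the
acceleration and the local attraction to solitons were obtained in \cite{KSK,KS}
under the Wiener condition, and scattering for small $\rho$ in \cite{IKS}; see
\cite{Sp} for a survey. For random fields of infinite energy, linear models were
treated in \cite{FKM,Du}. Jak\v si\'c and Pillet \cite{JP} proved return to
equilibrium for nonlinear confined systems coupled to a wave reservoir. A
confined particle, however, does not diffuse.

Mechanical derivations of Brownian motion usually involve a limit in the
parameters, such as large mass \cite{DGL} or low density \cite{BGS}. The
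classical results with fixed parameters concern equal masses on a line \cite{Ha}
and immobile periodic scatterers \cite{BS}. Closest to our problem are the
theorems of De Roeck and Fr\"ohlich \cite{DF} and De Roeck and Kupiainen
\cite{DK}. They prove diffusion for a heavy quantum particle on a lattice, with
an internal degree of freedom, weakly coupled to a thermal Bose field. Their
perturbative method does not cover the massless field in three dimensions, whose
correlations decay like $1/t$. We know of no earlier proof of diffusion, with
fixed parameters, for a classical particle coupled to a wave field in a
translation invariant way.

Our approach is nonperturbative. In the Lax--Phillips representation \cite{LP}
the thermal field is a white noise on $\R\times\Sp$. The particle is slower than
the waves, so it meets each part of the noise only once, and this yields a
Markov process. Related Markov structures appear in \cite{GLR,JP}, and the
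retarded time $t-\om\cdot q(t)$ is used as in \cite{KSK}. We compensate a
variation of the initial state by a variation of the noise and integrate by
parts, an idea of Malliavin calculus \cite{Bis,HM}. The outcome is a weak
Poincar\'e inequality in the sense of \cite{RW}, and Gordin's martingale method
\cite{Go} then gives (\ref{BM}). Three new facts make this scheme work.

I. The memory of the particle is unbounded, because its speed comes arbitrarily
close to one. We show that a memory longer than $K$ has probability at most
$Ce^{-cK}$ (Lemma \ref{memory}).

II. A long memory forces a large relativistic inertia. For this reason the
linearized flow grows only by a factor $e^{o(K)}$ during such a memory time
(Lemma \ref{gron}).

III. The linearized equation is exactly controllable by incoming waves, again at
a cost $e^{o(K)}$ (Proposition \ref{control}). The reason is that thermal
trajectories have limited smoothness, which prevents their variations from being
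radiationless. This use of roughness is in the spirit of the Norris lemma, in
the pathwise form of \cite{HP}.

The main theorem is stated in Section 2. Sections 3, 4 and 5 establish I, II and
III. Section 6 turns them into a variance inequality, Section 7 gives the decay
of correlations, and Section 8 proves (\ref{BM}). The invariance of the Gibbs
measure and the Gaussian estimates are checked in Appendices A and B.

\section{Main Results}

\subsection{Existence of Dynamics}

Let $\mathcal F=\dot H^1(\R^3)\oplus L^2(\R^3)$ be the space of real fields of
finite energy, and let $\mathcal E=\mathcal F\oplus\R^3\oplus\R^3$. From now on
$L^2$ stands for $L^2(\R\times\Sp,d\theta\,d\om)$, with scalar product
$\langle\cdot,\cdot\rangle$. Set
\[
\cR f(\theta,\om)=(8\pi^2)^{-1/2}\int_{\om\cdot x=-\theta}f\,dS,\qquad
\cJ(\psi,\pi)=\pa_\theta^2\cR\psi+\pa_\theta\cR\pi .
\]
The map $\cJ:\mathcal F\to L^2$ is unitary, and it transforms the free wave
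group into the shifts $u(\theta,\om)\mapsto u(\theta+t,\om)$; see
\cite[Chapter IV]{LP}. Put
\[
a=\cR\rho=\cJ(\Delta^{-1}\rho,0),\qquad
b(\theta)=-a'(\theta)=2^{-1/2}\,\theta\rho_1(|\theta|).
\]
Both functions are supported in $(-R,R)$, and $b\in H^2(\R)$ by (\ref{ro}). If
the odd function $b$ were smooth, then $\rho$ would be smooth. Hence (\ref{pw})
provides an integer $m\ge2$ such that
\begin{equation}\label{jumps}
b\in C^{m-1},\qquad b^{(m+1)}=\sum_{j=1}^J\kappa_j\,\de(\theta-s_j)+k(\theta),
\qquad J\ge1,\quad\kappa_j\ne0,\quad s_1<\dots<s_J,
\end{equation}
where $k$ is piecewise smooth. The interaction energy equals
$-\langle\cJ(\psi,\pi),a(\theta+\om\cdot q)\rangle$. Therefore a free wave with
initial representative $\xi$ acts on a particle at $(t,x)$ with the force
\[
F_\xi(t,x)=-\langle\xi,\om\,b(\theta-t+\om\cdot x)\rangle .
\]
Introduce the increasing functions $\tau_\om(t)=t-\om\cdot q(t)$, and let
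$U(t)=[\cJ(\psi(t),\pi(t))](\theta-t,\om)$. Then (\ref{sys}) becomes
\begin{equation}\label{sysU}
\dot q=v,\qquad\dot p=F_{U(t)}(t,q(t)),\qquad\dot U=b(\theta-\tau_\om(t)).
\end{equation}
The field seen from the particle, minus the soliton at rest, is represented by
\begin{equation}\label{w}
w(t)=U(t)(\theta+\tau_\om(t),\om)-a(\theta).
\end{equation}
The pair $(p,w)$ obeys the autonomous system
\begin{equation}\label{sysw}
\dot p=F_w(0,0),\qquad\dot w=(1-\om\cdot v)\pa_\theta w+(\om\cdot v)\,b .
\end{equation}
By translation invariance we always take $q(0)=0$. If $(p(0),w(0))=(p_0,\xi)$,
then $U(0)=\xi+a$, and (\ref{sysU}) reduces to
\begin{equation}\label{volt}
\dot q=v,\qquad
\dot p=F_\xi(t,q(t))+F_a(t,q(t))+\int_0^tF_b\big(t-s,q(t)-q(s)\big)\,ds .
\end{equation}
This is the last equation of (\ref{sys}) with the Duhamel formula for $\psi$
inserted, so it also describes distributional solutions of infinite energy. For
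each $L$ we have, uniformly in $x\in\R^3$,
\begin{equation}\label{cap}
\operatorname{area}\{\om\in\Sp:|t-\om\cdot x|\le L\}\le C_L(1+|t|)^{-1}.
\end{equation}
The convolutions $a*b$ and $b*b$ belong to $C^{2m}$ and are supported in
$(-2R,2R)$. Consequently,
\begin{equation}\label{ker}
|\pa^\alpha F_a(t,x)|+|\pa^\alpha F_b(t,x)|\le C(1+|t|)^{-1},\qquad
|\alpha|\le m+2,
\end{equation}
and $F_b(t,x)=0$ for $|t|-|x|\ge2R$.

\begin{definition}
i) $\cW$ is the space of distributions $\xi$ on $\R\times\Sp$ for which the
distribution $F_\xi$ belongs to $C^m(\R^4)$. It contains $L^2$. The phase space
is $\cX=\R^3\times\cW$, with its cylindrical $\sigma$-algebra.

ii) $\cA_+$ is the $\sigma$-algebra generated by $p$ and the restriction of $w$
to $\{\theta>-R\}$, and $\cA_-$ is generated by $p$ and the restriction of $w$
to $\{\theta<R\}$.
\end{definition}

The region $\theta>R$ carries the incoming waves, and $\theta<-R$ the outgoing
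ones.

\begin{pro}\label{exist}
For every $X=(p_0,\xi)\in\cX$ equation (\ref{volt}) has a unique global
solution, and the maps $S_tX=(p(t),w(t))$ form a measurable group on $\cX$. For
$\pm t\ge0$ the vectors $q(t)$, $p(t)$ are $\cA_\pm$-measurable, and
$S_t^{-1}\cA_\pm\subset\cA_\pm$.
\end{pro}

\begin{proof}
Equation (\ref{volt}) is a Volterra equation with locally Lipschitz data, and
$|q(t)|\le|t|$. So the Picard iterations converge on every bounded interval. The
group property follows from uniqueness. In the cone $|x|\le\pm t$ the force
$F_\xi$ depends only on the restriction of $\xi$ to $\{\pm\theta>-R\}$. Since
$\pm\tau_\om(t)\ge0$ for $\pm t\geq 0$, the last assertions follow from
(\ref{sysU}) and (\ref{w}).
\end{proof}

\subsection{Gibbs Measure and Main Result}

Fix $\beta>0$. The \emph{thermal field} $(\psi^\beta,\pi^\beta)$ consists of two
independent centered Gaussian fields with covariance operators
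$\beta^{-1}(-\Delta)^{-1}$ and $\beta^{-1}$. Since $\cJ$ is unitary, it is
represented by the white noise $\xi$ on $\R\times\Sp$ with
$\E\langle\xi,\phi\rangle^2=\beta^{-1}\|\phi\|^2$. Almost surely $\xi\in\cW$,
see Appendix B. We have, formally,
$\mathcal H=\sqrt{1+p^2}+\frac12\|w\|^2+{\rm const}$. Thus the \emph{Gibbs
measure} of the coupled system, seen from the particle, is the probability
measure
\[
\mu={\rm const}\cdot e^{-\beta\sqrt{1+p^2}}dp\otimes(\text{law of the white
noise})\qquad\text{on }\cX .
\]

\begin{pro}\label{inv}
The measure $\mu$ is invariant under $S_t$.
\end{pro}

The proof is given in Appendix A. We can now state the main result.

\begin{theorem}\label{main}
Let (\ref{ro}) and (\ref{pw}) hold, and let $\beta>0$.

i) $(S_t,\mu)$ is a Kolmogorov flow; in particular, it is mixing. If $f$ is
$\cA_+$-measurable and $g$ is $\cA_-$-measurable, then
\begin{equation}\label{mix}
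\big|\E_\mu[g\cdot f\circ S_t]-\E_\mu g\;\E_\mu f\big|
\le Ce^{-c(\log t)^{5/4}}\|f\|_{L^\infty(\mu)}\|g\|_{L^2(\mu)},\qquad t\ge1 .
\end{equation}

ii) The Green--Kubo integral
\begin{equation}\label{GK}
D=\frac13\int_0^\infty\E_\mu[v(0)\cdot v(t)]\,dt
\end{equation}
converges absolutely, $D>0$, and $\E_\mu|q(t)|^2=6Dt+\mathcal O(1)$ as
$t\to\infty$.

iii) Let the initial state either have the law $\mu$, or be equal to
$Y_0+(\psi^\beta,\pi^\beta,0,0)$ with an arbitrary $Y_0\in\mathcal E$. Then
\begin{equation}\label{ret}
\sup_{\Gamma\in\cA_+}\big|\PP\big((p(t),w(t))\in\Gamma\big)-\mu(\Gamma)\big|
\to0,\qquad t\to\infty,
\end{equation}
and (\ref{BM}) holds in the sense of weak convergence in $C([0,\infty),\R^3)$.
\end{theorem}

Here and below, $C$ and $c$ denote positive constants which depend only on
$\rho$ and $\beta$ and may change from line to line.

\section{Memory of the Particle}

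For $s\le t$ put
\begin{equation}\label{d}
d(s,t)=t-s-|q(t)-q(s)|=\min_\om\big(\tau_\om(t)-\tau_\om(s)\big)
\ge\int_s^t(1-|v|)\,dt' .
\end{equation}
This function is nondecreasing and $2$-Lipschitz in $t$. Once $d(s,t)\ge2R$, all
waves which touched the particle at time $s$ have left it. The next lemma says
that this happens quickly. Otherwise the particle would pile up a large field in
the forward direction, which is improbable in equilibrium.

\begin{lemma}\label{memory}
For each $L>0$ there are $C_L,c_L>0$ such that
$\mu\big(d(s,s+t)\le L\big)\le C_Le^{-c_Lt}$ for all $s\in\R$, $t\ge0$.
\end{lemma}

\begin{proof}
We may take $s=0$, by Proposition \ref{inv}, and $t$ large. The constants in
this proof depend on $L$. Since $b\ne0$, there is a real $\lambda$ with
$\int e^{\lambda\theta}b\,d\theta\ne0$. Cutting off a multiple of
$e^{\lambda\theta}$, we obtain $\phi_1\in C_0^\infty(\R)$ with
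\[
\int\phi_1(\theta)\,b(\theta-\tau)\,d\theta\ge1,\qquad 0\le\tau\le L+2 .
\]
Choose $0\le\phi_2\in C_0^\infty(0,L+2)$ equal to one on $[L,L+1]$.

Suppose that $d(0,t)\le L$, and let $y=q(t)$. If $\phi_2(t-\om\cdot y)\ne0$,
then $0\le\tau_\om(t')\le L+2$ for all $t'\in[0,t]$. Hence (\ref{sysU}) gives
\[
\langle U(t)-U(0),\phi_1(\theta)\phi_2(t-\om\cdot y)\rangle
\ge t\int_{\Sp}\phi_2(t-\om\cdot y)\,d\om
=\frac{2\pi t}{|y|}\int_{t-|y|}^{t+|y|}\phi_2\ge2\pi .
\]
Express $U$ through $w$ by (\ref{w}). The terms containing $a$ are
$\mathcal O(1/t)$ by (\ref{cap}). So one of the two random fields
\[
y\mapsto\langle w(0),\phi_1(\theta)\phi_2(t-\om\cdot y)\rangle,\qquad
y\mapsto\langle w(t),\phi_1(\theta+t-\om\cdot y)\phi_2(t-\om\cdot y)\rangle
\]
exceeds $3$ in absolute value somewhere in the ball $|y|\le t$. Both $w(0)$ and
$w(t)$ are white noises. Thus both fields are centered Gaussian, and by
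(\ref{cap}) their derivatives of order at most two have variance at most $C/t$.
Let $M$ be the maximum of the absolute value of either field over a unit cube.
The Sobolev embedding $H^2\subset L^\infty$ and Jensen's inequality give
$\E\,e^{ctM^2}\le C$. Summing over the cubes, we bound the probability in
question by $Ct^3e^{-9ct}$.
\end{proof}

\section{The Linearized Equation}

In Sections 4--6, $K$ is a sufficiently large integer, and
\[
\Lam=\exp(K^{4/5}),\qquad\cC=\{(t,x):|t|\le5K,\ |x|\le5K\}.
\]
We will use constantly that $K^C\ll\Lam$ and $\Lam^C\ll e^{cK}$.

\subsection{Typical Fields}

The letter $\Pi$ denotes a polynomial on $\Sp$ of degree at most $m+1$, and
$\|\Pi\|=\max_{\Sp}|\Pi|$. Set
\[
N_\Pi(t,x)=\langle\xi,\Pi(\om)\,b^{(m)}(\theta-t+\om\cdot x)\rangle .
\]
All derivatives of $F_\xi$ of order $m$ have this form. A
\emph{$\de$-configuration} is a collection of points ${\bf x}_j=(t_j,x_j)$,
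vectors ${\bf u}_j=\lambda_j(1,v_j)$ and polynomials $\Pi_j$, $j=1,\dots,J$,
such that
\begin{gather*}
|x_j|\le t_j\le4K,\qquad|v_j|\le1,\qquad\tfrac12\le\lambda_j\le\de^{-1/100},
\qquad\|\Pi_j\|\le\de^{-1/100},\\
\|\Pi_1\|=1,\qquad t_1-t_j-|x_1-x_j|\ge\de^{1/2}\quad\text{for }j\ge2 .
\end{gather*}

\begin{definition}
$\cG_K$ is the set of $\xi\in\cW$ with the following three properties.

(G1) $\|F_\xi\|_{C^m(\cC)}\le K$, and $\|N_\Pi\|_{C^{2/5}(\cC)}\le K\|\Pi\|$ for
all $\Pi$.

(G2) $\int_0^{4K}|\na F_\xi(t,x(t))|\,dt\le K\log K$ for every $1$-Lipschitz
path $x(t)$ with $x(0)=0$.

(G3) For every dyadic $\de\le\Lam^{-1}$ and every $\de$-configuration,
\[
\max_{0\le s\le\de}\Big|\sum_{j=1}^J\big[N_{\Pi_j}({\bf x}_j+s{\bf u}_j)
-N_{\Pi_j}({\bf x}_j)\big]\Big|\ge\de^{3/5}.
\]
\end{definition}

\begin{lemma}\label{typ}
The white noise belongs to $\cG_K$ with probability at least $1-e^{-K}$.
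\end{lemma}

This lemma concerns only the free field. It is proved in Appendix B.

Put $\ell=2R+3$ and $n_0=0$. Let $n_{j+1}$ be the least integer $n>n_j$ with
$d(n_j,n)\ge\ell$, and $n_{j+1}=\infty$ if there is none.

\begin{definition}
A state $X=(p_0,\xi)$ is \emph{admissible} if $|p_0|\le K$ and $\xi\in\cG_K$.
It is \emph{regular} if, in addition, $n_4\le4K$.
\end{definition}

For an admissible state, (\ref{volt}), (\ref{ker}) and (G1) give
\begin{equation}\label{apr}
\gamma(t):=\sqrt{1+p^2(t)}\le CK^2\quad\text{on }[0,4K],\qquad
\|p\|_{C^{m+1}[0,4K]}+\|q\|_{C^{m+2}[0,4K]}\le K^C .
\end{equation}

\subsection{Subexponential Growth}

Let $H=\R^3\oplus L^2$, and introduce on $\cX$ the seminorm
\[
\|X\|_*=|p_0|+\|F_\xi\|_{C^2(\cC)}.
\]
Since $b\in H^2(\R)$, we have $\|\zeta\|_*\le C\|\zeta\|_H$ for $\zeta\in H$.
The solution of (\ref{volt}) is continuously differentiable with respect to $X$
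along $H$. The derivative $(Q,P,\Psi)$ of $(q,p,U)$ in the direction
$\zeta=(P_0,\eta)$ solves
\begin{equation}\label{lin}
\dot Q=BP,\qquad\dot P=AQ+F_{\Psi(t)}(t,q(t)),\qquad
\dot\Psi=(\om\cdot Q)\,b'(\theta-\tau_\om(t)),
\end{equation}
with initial data $(0,P_0,\eta)$. The matrices $A(t)=\na F_{U(t)}(t,q(t))$ and
$B(t)=\gamma^{-1}(I-v\otimes v)$ are symmetric. For $t\le 4K$ they satisfy, by
(\ref{ker}),
\[
|A|\le|\na F_\xi(t,q(t))|+C\log K,\qquad|B|=\gamma^{-1},\qquad
|B^{-1}|=\gamma^3 .
\]
Eliminating $\Psi$, we get
\begin{equation}\label{lin2}
\dot P=AQ+F_\eta(t,q(t))-\int_0^t\na F_b\big(t-s,q(t)-q(s)\big)Q(s)\,ds .
\end{equation}

\begin{lemma}\label{gron}
Let $X$ be admissible and $T=\min(n_4,4K)$. Suppose that functions $Q,P$
satisfy, on an interval $[t',t'']\subset[0,T]$ and with a constant $f\ge0$,
\[
|\dot Q|\le(\gamma^{-1}+K^{-1})|P|+f,\qquad
|\dot P|\le\big(|\na F_\xi(t,q(t))|+C\log K\big)\max_{[t',t]}|Q|+f .
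\]
Then $|Q|+|P|\le\Lam\big(|Q(t')|+|P(t')|+f\big)$ on $[t',t'']$. The same holds
with the direction of time reversed.
\end{lemma}

\begin{proof}
We have $d(n_j,t)\le\ell+2$ for $n_j\le t\le n_{j+1}$, and
$\gamma^{-2}\le2(1-|v|)$. By (\ref{d}), $\int_0^T\gamma^{-2}dt\le8(\ell+2)$.
Hence $\int_0^T\gamma^{-1}dt\le C\sqrt K$. Apply Gronwall's inequality to
$K^{1/4}\max_{[t',t]}|Q|+\max_{[t',t]}|P|$. By (G2) the exponent is at most
\[
\int_0^T\Big[K^{1/4}(\gamma^{-1}+K^{-1})
+K^{-1/4}\big(|\na F_\xi(t,q(t))|+C\log K\big)\Big]dt\le CK^{3/4}\log K .
\]
This is $o(K^{4/5})$, and the remaining factors are powers of $K$.
\end{proof}

\begin{lemma}\label{stab}
Let $X$ be admissible, and fix $T=\min(n_4(X),4K)$. On the ball
$\|X'-X\|_*\le\Lam^{-2}$ the following hold for $0\le t\le T$.

i) The map $X'\mapsto(q(t),p(t))$ is $2\Lam$-Lipschitz for $\|\cdot\|_*$.

ii) The solution operator $\zeta\mapsto(Q(t),P(t),\Psi(t))$ of (\ref{lin}),
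acting from $H$ to $\R^6\oplus L^2$, has norm at most $\Lam^C$ and is a
$\Lam^C$-Lipschitz function of $X'$.
\end{lemma}

\begin{proof}
Take $X',X''$ in the ball. As long as both trajectories $(q,p)$ stay within
$K^{-2}$ of that of $X$, their difference satisfies the hypotheses of Lemma
\ref{gron} with $f=\|X'-X''\|_*$. This follows from (\ref{volt}), (\ref{ker})
and (G1). Taking first $X''=X$ and noting that $2\Lam^{-1}<K^{-2}$, we see that
the trajectories stay that close up to time $T$. This proves i).

Lemma \ref{gron} now applies to (\ref{lin2}) at each $X'$ and gives the norm
bound in ii). By i), (G1) and $b\in H^2$, the following objects are
$\Lam^2$-Lipschitz in $X'$: the matrices $A$ and $B$, the kernel in
(\ref{lin2}), and the elements $b(\theta-\tau_\om(t))$, $b'(\theta-\tau_\om(t))$
of $L^2$. It remains to apply Lemma \ref{gron} to the difference of two
solutions with the same $\zeta$.
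\end{proof}

Denote by $\nu_p$ the law of $(p,\xi)$, where $p\in\R^3$ is fixed and $\xi$ is
the white noise.

\begin{lemma}\label{reg}
We have $\mu(X\text{ is not regular})\le e^{-cK}$. Moreover, for every
$p_0\in\R^3$,
\[
\nu_{p_0}(X\text{ is not regular})\to0,\qquad K\to\infty .
\]
\end{lemma}

\begin{proof}
If $n_4>4K$, then $d(n,n+K)<\ell$ for some integer $n\in[0,3K]$. So the first
claim follows from Lemmas \ref{memory} and \ref{typ} and the exponential decay
of the law of $p$.

Now let $(p_0,\xi)$ be admissible with $n_4>4K$. By Lemma \ref{stab} i), each
state $(p,\xi)$ with $|p-p_0|\le\Lam^{-2}$ has $d(n,n+K)\le\ell+1$ for some
integer $n\in[0,3K]$. Integrating in $p$ and using Lemma \ref{memory}, we find
that the probability of such $\xi$ is at most $C(p_0)\Lam^6Ke^{-cK}$, which
tends to zero.
\end{proof}

\section{Controllability by Incoming Waves}

Split $H=H_-\oplus H_+$, where $H_-=\R^3\oplus L^2(\theta<R)$ and
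$H_+=L^2(\theta>R)$. For $T>0$ and $y\in\R^3$ put
\[
\Omega=\{(\theta,\om):\theta>T-\om\cdot y-R-2\},\qquad
\cL\zeta=\big(Q(T),P(T),\Psi(T)|_\Omega\big)\in\R^6\oplus L^2(\Omega).
\]
Let $\cM$ be the restriction of $\cL$ to $H_+$. The following proposition, which
implies that $\cM$ is onto, is the central step of the proof.

\begin{pro}\label{control}
Let $X$ be regular, $T=n_4$ and $|y-q(T)|\le1$. Then
$\|\cM^*\Upsilon\|\ge\Lam^{-C}\|\Upsilon\|$ for all
$\Upsilon\in\R^6\oplus L^2(\Omega)$.
\end{pro}

\begin{proof}
Let $\Upsilon=(g_T,z_T,V_T)$ have norm one, and extend $V_T$ by zero outside
$\Omega$. Put $\ve=\|\cM^*\Upsilon\|$; we may assume $\ve\le1$. Since
$d(n_3,T)\ge2R+3$, we have
\begin{equation}\label{Om}
\Omega\subset\{\theta>\tau_\om(n_3)+R\}.
\end{equation}

\emph{Step i) The adjoint equation.} Solve backwards from
$(g,z,V)(T)=\Upsilon$ the system
\begin{equation}\label{adj}
\dot z=-Bg,\qquad\dot g=-Az-\langle V,\om\,b'(\theta-\tau_\om(t))\rangle,\qquad
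\dot V=(\om\cdot z)\,b(\theta-\tau_\om(t)).
\end{equation}
The quantity $g\cdot Q+z\cdot P+\langle V,\Psi\rangle$ is constant for every
solution of (\ref{lin}). Therefore
\begin{equation}\label{eps}
\ve=\|V(0)\|_{L^2(\theta>R)} .
\end{equation}
For any $t'\in[0,T]$ the equation for $g$ can be written as
\begin{equation}\label{adj2}
\dot g=-Az-\langle V(t'),\om\,b'(\theta-\tau_\om(t))\rangle
+\int_{t'}^t\na F_b\big(t-s,q(t)-q(s)\big)z(s)\,ds .
\end{equation}
Take $t'=T$ and apply Lemma \ref{gron} backwards to the pair $(z,g)$. Together
with (\ref{apr}) this gives $|z|+|g|\le C\Lam$ and $|\ddot z|\le\Lam^2$ on
$[0,T]$.

\smallskip
\emph{Step ii) A lower bound for $z$.} Put $\sigma=\max_{[n_1,n_2]}|z|$.
Interpolation between $z$ and $\ddot z$ gives $|\dot z(n_2)|\le
C\Lam\sqrt\sigma$, whence $|z(n_2)|+|g(n_2)|\le\Lam^2\sqrt\sigma$. Consider
(\ref{adj2}) with $t'=0$ and $t\ge n_2$. The term containing $V(0)$ is
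$\mathcal O(\ve)$ by (\ref{eps}), because $\tau_\om(t)>2R$. The kernel vanishes
for $s\le n_1$, and the integral over $[n_1,n_2]$ is $\mathcal O(\sigma\log K)$.
So Lemma \ref{gron} yields
\[
|z|+|g|\le\Lam^C(\ve+\sqrt\sigma)\qquad\text{on }[n_2,T].
\]
By (\ref{Om}), we have
$V_T=V(0)+\int_{n_3}^T(\om\cdot z)\,b(\theta-\tau_\om(t))\,dt$ on $\Omega$. Thus
$1=\|\Upsilon\|\le\Lam^C(\ve+\sqrt\sigma)$. Either $\ve\ge\Lam^{-C}$, and we are
done, or
\begin{equation}\label{zlow}
|z(t_1)|\ge\Lam^{-C}\qquad\text{for some }t_1\in[n_1,n_2].
\end{equation}
Assume (\ref{zlow}) from now on.

\smallskip
\emph{Step iii) Radiation in one direction.} By (\ref{eps}), a set of
directions $e\in\Sp$ of positive measure satisfies
$\|V(0)(\cdot,e)\|_{L^2(R,\infty)}\le\ve$. For such $e$ define $Z$ on
$[0,\tau_e(n_3)]$ by
\[
Z(\tau_e(t))=\bar z(t):=\frac{e\cdot z(t)}{1-e\cdot v(t)} .
\]
Let $I=[R,\tau_e(n_3)-R]$. By (\ref{Om}) and the last equation of (\ref{adj}),
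$V(0)(\cdot,e)=-b*Z$ on $I$ for almost every $e$. We can therefore fix $e$ with
\begin{equation}\label{rad}
\|b*Z\|_{L^2(I)}\le\ve .
\end{equation}

We next isolate the least regular part of $Z$. On $[0,n_3]$ use (\ref{adj2})
with $t'=T$; the term containing $V_T$ vanishes there by (\ref{Om}). Repeated
differentiation, with (\ref{ker}), (\ref{apr}) and (G1), shows that
$g\in C^m[0,n_3]$ and $z\in C^{m+1}[0,n_3]$, with norms at most $\Lam^C$. Write
$f_1\simeq f_2$ if $f_1-f_2$ and its Lipschitz constant on $[0,n_3]$ are bounded
by $\Lam^C$. Compute $p^{(m+1)}$ from (\ref{volt}) and $g^{(m)}$ from
(\ref{adj2}). Every term is $\simeq0$, except those in which $F_\xi$ carries $m$
derivatives. The operator $\pa_t+v\cdot\na$ acts on functions of
$\theta-t+\om\cdot x$ as $(\om\cdot v-1)\pa_\theta$. Hence
\begin{align*}
v^{(m+1)}&\simeq Bp^{(m+1)}\simeq
-\big\langle\xi,\,B\om\,(\om\cdot v-1)^m\,b^{(m)}(\theta-\tau_\om(t))\big\rangle,\\
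z^{(m+1)}&\simeq-Bg^{(m)}\simeq
-\big\langle\xi,\,B\om\,(\om\cdot z)(\om\cdot v-1)^{m-1}\,
b^{(m)}(\theta-\tau_\om(t))\big\rangle .
\end{align*}
Since $K^{-C}\le1-e\cdot v\le2$, the chain rule gives
\begin{equation}\label{top}
Z^{(m+1)}(\tau_e(t))\simeq
\frac{e\cdot z^{(m+1)}+\bar z\;e\cdot v^{(m+1)}}{(1-e\cdot v)^{m+2}}
\simeq N_{\Pi^t}(t,q(t)),
\end{equation}
where
\[
\Pi^t(\om)=-\frac{(Be\cdot\om)\,(\om\cdot v-1)^{m-1}\,
\big[\om\cdot(z+\bar zv)-\bar z\big]}{(1-e\cdot v)^{m+2}} .
\]
This polynomial has norm at most $\Lam^C$ and is $\Lam^C$-Lipschitz in $t$. A
product of $m+1$ nonzero affine functions cannot vanish identically on $\Sp$. By
compactness, its norm is at least $c$ times the product of their norms. The
factor in square brackets has norm $|z+\bar zv|+|\bar z|\ge|z|$, and
$|Be|\ge\gamma^{-3}$. So (\ref{zlow}) implies
\begin{equation}\label{Pilow}
\|\Pi^{t_1}\|\ge\Lam^{-C}.
\end{equation}

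\smallskip
\emph{Step iv) Comparison with the roughness of the field.} By (\ref{top}) and
(G1), the norm of $Z$ in the H\"older space $C^{m+1,2/5}$ is at most $\Lam^C$.
By (\ref{jumps}), the same is true of $b*Z$ in $C^{2m+2,2/5}(I)$, and
\[
(b*Z)^{(2m+2)}(\theta)=\sum_j\kappa_jZ^{(m+1)}(\theta-s_j)
+\big(k*Z^{(m+1)}\big)(\theta),\qquad\theta\in I .
\]
Interpolating with (\ref{rad}) on unit intervals, we bound the left side by
$\Lam^C\ve^\alpha$, where $\alpha>0$ depends only on $m$. The last term is
$\Lam^C$-Lipschitz, because $k$ has bounded variation. Put
$\theta_0=\tau_e(t_1)+s_1$. Then $[\theta_0,\theta_0+1]\subset I$ by the choice
of $\ell$, and for $0\le s\le\de\le1$,
\begin{equation}\label{smooth}
\Big|\sum_j\kappa_j\big[Z^{(m+1)}(\theta_0-s_j+s)-Z^{(m+1)}(\theta_0-s_j)\big]
\Big|\le\Lam^C(\de+\ve^\alpha).
\end{equation}
Define $t_j\in[0,n_3]$ by $\tau_e(t_j)=\theta_0-s_j$; for $j=1$ this agrees with
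(\ref{zlow}). Set
\[
{\bf x}_j=(t_j,q(t_j)),\qquad{\bf u}_j=\frac{(1,v(t_j))}{1-e\cdot v(t_j)},\qquad
\Pi_j=\frac{\kappa_j\Pi^{t_j}}{\|\kappa_1\Pi^{t_1}\|}.
\]
For $j\ge2$ we have $t_1-t_j\ge(s_j-s_1)/2$, so $d(t_j,t_1)\ge K^{-C}$ by
(\ref{d}) and (\ref{apr}). In view of (\ref{Pilow}), these data form a
$\de$-configuration for every $\de\le\Lam^{-C}$.

If $\tau_e(t)=\theta_0-s_j+s$ with $0\le s\le\de$, then
$(t,q(t))={\bf x}_j+s{\bf u}_j+\mathcal O(K^C\de^2)$. By (\ref{top}) and (G1),
the $j$-th square bracket in (\ref{smooth}) equals
\[
N_{\Pi^{t_j}}({\bf x}_j+s{\bf u}_j)-N_{\Pi^{t_j}}({\bf x}_j)
+\mathcal O(\Lam^C\de^{4/5}).
\]
Now (G3), (\ref{Pilow}) and (\ref{smooth}) provide a constant $C_1\ge1$ such
that
\[
\de^{3/5}\le\Lam^{C_1}(\de^{4/5}+\ve^\alpha)\qquad
\text{for all dyadic }\de\le\Lam^{-C_1}.
\]
Take $\de$ between $\frac12\Lam^{-6C_1}$ and $\Lam^{-6C_1}$. Then
$\Lam^{C_1}\de^{4/5}\le\frac12\de^{3/5}$, and we obtain $\ve\ge\Lam^{-C}$.
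\end{proof}

\begin{remark}
The condition $\rho\notin C^\infty$ is needed only for (G3) and its use in this
proof.
\end{remark}

\section{Variance Inequality}

We first use Proposition \ref{control} to cancel an arbitrary variation
$\zeta\in H_-$ by an incoming wave which depends regularly on the state.

\begin{lemma}\label{field}
There are maps $\chi:\cX\to[0,1]$ and $h$ from $\cX$ to the bounded operators
$H_-\to H_+$ with the following properties.

i) Both maps are bounded by $\Lam^C$ and are $\Lam^C$-Lipschitz for
$\|\cdot\|_*$. Moreover, $\chi=1$ within distance $\Lam^{-C}$ of every regular
state.

ii) For every $X\in\cX$ and $\zeta\in H_-$, the solution of (\ref{lin})
corresponding to the direction $\chi(X)\zeta+h(X)\zeta$ satisfies, at $t=4K$,
\begin{equation}\label{null}
Q(t)=P(t)=0,\qquad\Psi(t)=0\quad\text{for }\theta>\tau_\om(t)-R .
\end{equation}
\end{lemma}

\begin{proof}
For an integer $T\le4K$ and $y\in\mathbb Z^3$, let $\cX_{T,y}$ be the set of
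regular states with $n_4=T$ and $|q(T)-y|\le1$. These sets cover the regular
states, and at most $CK^4$ of them are nonempty. Fix a nonempty one, and
consider $\cL$ and $\cM$ for these $T,y$ as functions of the state. By Lemma
\ref{stab} and Proposition \ref{control}, there is $r=\Lam^{-C}$ such that
$\cM\cM^*\ge\Lam^{-C}$ and $|q(T)-y|\le2$ on each ball of radius $3r$ centered
in $\cX_{T,y}$. On each such ball the operator
\[
h_{T,y}=-\cM^*(\cM\cM^*)^{-1}\cL|_{H_-}
\]
is bounded and Lipschitz with constants $\Lam^C$, and
$\cL(\zeta+h_{T,y}\zeta)=0$. Since $\Omega\supset\{\theta>\tau_\om(T)-R\}$, the
direction $\zeta+h_{T,y}\zeta$ gives (\ref{null}) at $t=T$. For $t\ge T$ the
solution of (\ref{lin}) is then $Q=P=0$, $\Psi(t)=\Psi(T)$. So (\ref{null})
holds at $t=4K$ as well.

Let $\chi_{T,y}=\min\{1,(2-\operatorname{dist}(X,\cX_{T,y})/r)_+\}$, the
distance being taken in $\|\cdot\|_*$. The product $\chi_{T,y}h_{T,y}$, extended
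by zero, is $\Lam^C$-Lipschitz on $\cX$. Indeed, for two points at distance at
most $r$ we use the bounds on one ball, and for other pairs we use boundedness.
Since (\ref{null}) is a linear condition, we can take
\[
\chi=\frac{\sum\chi_{T,y}}{\max\{1,\sum\chi_{T,y}\}},\qquad
h=\frac{\sum\chi_{T,y}h_{T,y}}{\max\{1,\sum\chi_{T,y}\}} .\qedhere
\]
\end{proof}

Split the white noise into its independent parts $\xi_-$ and $\xi_+$, carried by
$\{\theta<R\}$ and $\{\theta>R\}$. Write $X=X_-+\xi_+$ with $X_-=(p_0,\xi_-)$,
and $\mu=\mu_-\otimes\mu_+$. Let $\E_+$ and $\Var_+$ be the expectation and the
variance in $\xi_+$ for fixed $X_-$. Thus $\E_+$ is the conditional expectation
given $\cA_-$. We need two standard facts.

(a) Let $u$ be a bounded $H_+$-valued function of $\xi_+$ which is $L$-Lipschitz
for $\|\cdot\|_*$. Then it has a Gaussian divergence $\dv u$, such that
$\E_+[\pa_u\Phi]=\E_+[\Phi\dv u]$ for all $\Phi$ in the Gaussian Sobolev space
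$W^{1,2}(\mu_+)$, and
\begin{equation}\label{div}
\E_+(\dv u)^2\le C\,\E_+\big(\|u\|^2+\|\na u\|_{HS}^2\big)
\le C\sup\|u\|^2+CK^4L^2 .
\end{equation}
See \cite[Section 5.11]{Bog} for the differentiability of Lipschitz maps, and
\cite[Proposition 1.3.1]{Nu} for the first inequality. For the second, note that
an operator $O$ on $H_+$ with $\|O\eta\|\le L\|\eta\|_*$ satisfies
$\|O\|_{HS}^2\le\beta L^2\,\E\|\xi\|_*^2$. This is seen by applying $O$ to
finite-dimensional orthogonal projections of $\xi$ and using Jensen's
inequality. Finally, $\E\|\xi\|_*^2\le CK^4$ by Appendix B.

(b) The Poincar\'e inequality $\Var_{\mu_-}G\le C\,\E_{\mu_-}\|\na G\|^2_{H_-}$
holds for measurable functions $G$ which are Lipschitz along $H_-$. Indeed, it
holds for Gaussian measures \cite[Section 5.5]{Bog} and for log-concave
probability measures on $\R^3$ \cite{Bob}, and it passes to products.

A \emph{test observable} is a function
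\[
\Phi(X)=f\big(q(4K),\,p(4K),\,\langle w(4K),\phi_1\rangle,\dots,
\langle w(4K),\phi_n\rangle\big),
\]
where $f\in C^1_b$, $|f|\le1$, and the $\phi_i$ are smooth with compact support
in $\{\theta>-R\}$.

\begin{lemma}\label{grad}
Let $\Phi$ be a test observable, $G(X_-)=\E_+[\chi\Phi]$, and
$\varpi(X_-)=\mu_+(X\text{ is not regular})$. Then for every $X_-$ and every
unit vector $\zeta\in H_-$,
\[
\limsup_{s\to0}\frac{|G(X_-+s\zeta)-G(X_-)|}{|s|}
\le\Lam^C\big(\sqrt{\Var_+\Phi}+\varpi\big).
\]
In particular, $G$ is $\Lam^C$-Lipschitz along $H_-$, uniformly in $\Phi$.
\end{lemma}

\begin{proof}
By (\ref{w}), the variation of $\langle w(t),\phi\rangle$ equals
\[
\langle\Psi(t),\phi(\theta-\tau_\om(t),\om)\rangle
+\langle U(t),(\om\cdot Q(t))\,\pa_\theta\phi(\theta-\tau_\om(t),\om)\rangle .
\]
Hence (\ref{null}) implies that
\begin{equation}\label{cancel}
\chi\,\pa_\zeta\Phi=-\pa_{h\zeta}\Phi\qquad\text{on }\cX .
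\end{equation}
The same formula and the ordinary Gronwall inequality for (\ref{lin2}) bound the
gradient of $\Phi$ along $H$ by a multiple of the exponential of a measurable
seminorm of $X$ (depending on $K$ and $\Phi$). By Fernique's theorem,
$\Phi\in W^{1,2}(\mu_+)$, and we may differentiate $\Phi$ under $\E_+$. Write
\[
G(X_-+s\zeta)-G(X_-)=\E_+\big[\chi(X)\big(\Phi(X+s\zeta)-\Phi(X)\big)\big]
+\E_+\big[\big(\chi(X+s\zeta)-\chi(X)\big)\Phi(X+s\zeta)\big].
\]
For small $s$ the second term is at most $\Lam^C|s|\varpi$ in absolute value, by
Lemma \ref{field} i). By (\ref{cancel}), the first term divided by $s$ converges
to
\[
-\E_+[\pa_{h\zeta}\Phi]=-\E_+\big[(\Phi-\E_+\Phi)\dv(h\zeta)\big].
\]
The Cauchy--Schwarz inequality and (\ref{div}) finish the proof.
\end{proof}

\begin{pro}\label{var}
Let $f$ be a function on $\R^3\times\cX$, measurable for the product of the
Borel $\sigma$-algebra and $\cA_+$, with $|f|\le1$. Then
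$\Phi(X)=f(q(4K),S_{4K}X)$ satisfies
\begin{equation}\label{varin}
\Var_\mu\Phi\le\Lam^C\,\E_\mu\Var_+\Phi+e^{-cK}.
\end{equation}
\end{pro}

\begin{proof}
Every such $\Phi$ is an $L^2(\mu)$-limit of test observables, so let $\Phi$ be
one. We have $|\E_+\Phi-G|\le\varpi\le1$. By (b) and Lemma \ref{grad},
\[
\Var_\mu\Phi=\E_\mu\Var_+\Phi+\Var_{\mu_-}\E_+\Phi
\le\Lam^C\big(\E_\mu\Var_+\Phi+\E_\mu\varpi\big).
\]
Lemma \ref{reg} gives $\Lam^C\E_\mu\varpi\le e^{-cK}$, with a smaller $c$.
\end{proof}

\section{Decay of Correlations}

Here we prove Theorem \ref{main} i). In this section $\|\cdot\|$ is the norm of
$L^2(\mu)$. By Proposition \ref{exist}, the $\sigma$-algebras
$\cB_t=S_t^{-1}\cA_-$ increase with $t$, and $v(s)$ is $\cB_t$-measurable for
$s\le t$. For an $\cA_+$-measurable $f\in L^2(\mu)$ and $t\ge0$, put
\[
\cP_tf=\E_+[f\circ S_t].
\]
This function depends only on $p_0$ and the restriction of $\xi$ to
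$\{|\theta|<R\}$. So it is measurable for both $\cA_+$ and $\cA_-$, up to null
sets. The invariance of $\mu$ gives the Markov property
\begin{equation}\label{markov}
\E_\mu[f\circ S_{s+t}\mid\cB_s]=(\cP_tf)\circ S_s .
\end{equation}
Hence $\cP_t$ is a semigroup. It preserves the mean and contracts the norms of
$L^2(\mu)$ and $L^\infty(\mu)$.

\smallskip
\emph{Step i)} Let $|f|\le1$ and $\E_\mu f=0$. For $\Phi=f\circ S_{4K}$,
inequality (\ref{varin}) reads
\[
\|f\|^2\le\Lam^C\big(\|f\|^2-\|\cP_{4K}f\|^2\big)+e^{-cK}.
\]
Equivalently,
\[
\|\cP_{4K}f\|^2-e^{-cK}\le(1-\Lam^{-C})\big(\|f\|^2-e^{-cK}\big).
\]
Iterating $n=\lceil K\Lam^C\rceil$ times, we get
$\|\cP_tf\|^2\le e^{-K}+e^{-cK}$ for $t\ge4Kn$. For a given large $t$, this
condition allows $K\ge c(\log t)^{5/4}$. Therefore every bounded
$\cA_+$-measurable $f$ satisfies
\begin{equation}\label{decay}
\|\cP_tf-\E_\mu f\|\le Ce^{-c(\log t)^{5/4}}\|f\|_{L^\infty(\mu)},\qquad t\ge1 .
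\end{equation}
This proves (\ref{mix}).

\smallskip
\emph{Step ii)} The Kolmogorov property requires that the $\cB_t$ generate the
full $\sigma$-algebra and have trivial intersection, modulo null sets. Let
$\phi$ be a test function supported in $\{|\theta|\le L\}$. By (\ref{sysU}) and
(\ref{w}), on the event $d(0,t)>L$ the variable $\langle\xi,\phi\rangle$ can be
recovered from the trajectory on $[0,t]$ and the restriction of $w(t)$ to
$\{\theta<R\}$. The probability of this event tends to one by Lemma
\ref{memory}. So the $\cB_t$ generate the full $\sigma$-algebra.

The same argument for negative times shows that the functions $f\circ S_{-s}$,
with $s\ge0$ and $f$ bounded and $\cA_+$-measurable, are dense in $L^2(\mu)$.
For them, (\ref{markov}) and (\ref{decay}) give
\[
\big\|\E_\mu[f\circ S_{-s}\mid\cB_{-t}]-\E_\mu f\big\|
=\|\cP_{t-s}f-\E_\mu f\|\to0,\qquad t\to\infty .
\]
Hence $\bigcap_t\cB_t$ is trivial.\hfill$\Box$

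\section{Brownian Asymptotics}

It remains to prove Theorem \ref{main} ii) and iii). We treat the equilibrium
first, and then the other initial states.

\subsection{Asymptotics in Equilibrium}

The velocity is bounded and has mean zero. By (\ref{mix}), its correlation
function decays faster than any power of $t$. So (\ref{GK}) converges, and
\[
\E_\mu|q(t)|^2=2\int_0^t(t-s)\,\E_\mu[v(0)\cdot v(s)]\,ds=6Dt+\mathcal O(1).
\]
By (\ref{decay}), the integral $\varphi=\int_0^\infty\cP_tv\,dt$ converges in
$L^2(\mu)$. It is measurable for both $\cA_+$ and $\cA_-$. By (\ref{markov}),
\[
M_t:=q(t)+\varphi\circ S_t-\varphi
=\int_0^\infty\big(\E_\mu[v(s)\mid\cB_t]-\E_\mu[v(s)\mid\cB_0]\big)\,ds
\]
is a square integrable martingale. Its increments $M_{n+1}-M_n=M_1\circ S_n$ are
stationary, and they are ergodic since the flow is mixing. As $M_n-q(n)$ is
bounded in $L^2(\mu)$, we have $\E_\mu|M_1|^2=6D$. By rotation invariance, the
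covariance matrix of $M_1$ is $2D$ times the identity.

A square integrable martingale with stationary ergodic increments converges,
under the diffusive scaling, to the Brownian motion with the covariance of one
increment \cite[Section 18]{Bil}. Moreover,
$n^{-1/2}\max_{j\le n}|\varphi\circ S_j|\to0$ in probability because
$\varphi\in L^2(\mu)$, and $|\dot q|\le1$. This proves (\ref{BM}) for the
initial law $\mu$.

Suppose that $D=0$. Then $M_t=0$, that is, $\varphi=q(t)+\varphi\circ S_t$
almost surely for each $t\geq 0$. Hence, for each component $\varphi_i$,
Proposition \ref{var} applies to $\Phi=\tanh\varphi_i$ for all large $K$. But
$\Var_+\Phi=0$, since $\varphi$ is $\cA_-$-measurable. Letting $K\to\infty$, we
find that $\varphi$ is constant. Then $q(t)\equiv0$ almost surely, which
contradicts $\mu(p=0)=0$. Thus $D>0$.

\subsection{Asymptotics for Arbitrary Initial States}

Let the initial state be $Y_0+(\psi^\beta,\pi^\beta,0,0)$. The law of the
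thermal field is translation invariant, so we can again assume $q(0)=0$. Then
$X=(p_0,\eta+\xi)$ with fixed $p_0\in\R^3$ and $\eta\in L^2$. By the
Cameron--Martin theorem, the law $\nu$ of $X$ is absolutely continuous with
respect to $\nu_{p_0}$. It is singular with respect to $\mu$, and we first show
that the singular part disappears in time.

Let $\ve_K=\nu_{p_0}(X\text{ is not regular})$. By Lemmas \ref{field} i) and
\ref{grad}, every test observable satisfies
\begin{align*}
|\E_{\nu_p}\Phi-\E_{\nu_{p_0}}\Phi|
&\le\E_{\nu_p}(1-\chi)+\E_{\nu_{p_0}}(1-\chi)+\E|G(p,\xi_-)-G(p_0,\xi_-)|\\
&\le2\ve_K+\Lam^C|p-p_0| .
\end{align*}
By approximation in $L^1(\nu_p+\nu_{p_0})$, the final bound extends to
$\Phi={\bf1}_\Gamma\circ S_{4K}$ with $\Gamma\in\cA_+$. If $\mu(\Gamma)=0$, then
$\nu_p(S_{4K}^{-1}\Gamma)=0$ for almost all $p$, by Proposition \ref{inv}.
Letting $p\to p_0$ along such $p$, we get
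$\nu_{p_0}(S_{4K}^{-1}\Gamma)\le2\ve_K$. Since $\ve_K\to0$ by Lemma \ref{reg},
and $\nu\ll\nu_{p_0}$,
\[
\sup\{\nu(S_{4K}^{-1}\Gamma):\ \Gamma\in\cA_+,\ \mu(\Gamma)=0\}\to0,\qquad
K\to\infty .
\]
So for large $K$ the law of $S_{4K}X$, restricted to $\cA_+$, is arbitrarily
close in total variation to a probability measure $g\mu$. By Step ii) of Section
7 we can take $g$ bounded and $\cB_s$-measurable for some $s$. The error does
not grow under the evolution, since $S_t^{-1}\cA_+\subset\cA_+$ for $t\ge0$. For
the initial law $g\mu$, the convergence (\ref{ret}) follows from (\ref{mix})
applied to $g\circ S_{-s}$. Hence (\ref{ret}) holds for $\nu$.

Finally, the path $t\mapsto q(s+t)-q(s)$, $t\ge0$, is an $\cA_+$-measurable
function of $S_sX$. By (\ref{ret}), its law converges in total variation to the
equilibrium law of $q$ as $s\to\infty$. On the other hand, this path differs
from $q(t)$ by at most $2s$, which is negligible in (\ref{BM}). Letting first
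$\ve\to0$ and then $s\to\infty$, we obtain (\ref{BM}) for $\nu$. Theorem
\ref{main} is proved.\hfill$\Box$

\appendix

\section{Invariance of the Gibbs Measure}

We prove Proposition \ref{inv} by splitting (\ref{sysw}) into the two systems
\[
\text{(I)}\quad\dot p=F_w(0,0),\ \ \dot w=(\om\cdot v)\,b;\qquad\qquad
\text{(II)}\quad\dot p=0,\ \ \dot w=(1-\om\cdot v)\pa_\theta w .
\]
For fixed $p$, the flow (II) shifts $w$ in $\theta$ by an amount depending only
on $\om$. Hence it preserves $\mu$.

To treat (I), put $y=-F_w(0,0)=\langle w,\om b\rangle\in\R^3$ and
$c_b=\frac{4\pi}3\int b^2d\theta$. Under $\mu$, the variables $p$, $y$ and
$w^\perp=w-c_b^{-1}(\om\cdot y)b$ are independent. The density of $(p,y)$ is
proportional to $\exp[-\beta(\sqrt{1+p^2}+|y|^2/(2c_b))]$. System (I) reads
$\dot p=-y$, $\dot y=c_bv$, $\dot w^\perp=0$. It preserves this density and the
Lebesgue measure on $\R^6$, and so it preserves $\mu$.

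Fix $t_*>0$, and apply (I) and (II) alternately, $n$ times each, with the step
$\Delta=t_*/n$. The resulting map preserves $\mu$. Let $[t]$ be the largest
multiple of $\Delta$ not exceeding $t$, and set
$q(j\Delta)=\Delta\sum_{i=1}^jv(i\Delta)$. The momentum and the final field in
this scheme are given by
\begin{gather*}
\dot p(t)=F_\xi([t],q([t]))
+\int_0^tF_{(\om\cdot v(s))b}\big([t]-[s],\,q([t])-q([s])\big)\,ds,\\
w(t_*)(\theta-\tau_\om(t_*),\om)=\xi
+\int_0^{t_*}(\om\cdot v(s))\,b\big(\theta-\tau_\om([s])\big)\,ds .
\end{gather*}
The solution of (\ref{sysw}) satisfies the same equations without the square
brackets and with $\dot q=v$. Since $|v|\le1$, all arguments stay in a fixed
compact set, on which the coefficients are Lipschitz. By Gronwall's inequality,
for each $X$ the two trajectories differ by $\mathcal O(\Delta)$. Then the final
fields converge as distributions when $n\to\infty$. Dominated convergence for
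bounded continuous cylindrical functions shows that $S_{t_*}$ preserves $\mu$.
\hfill$\Box$

\section{Gaussian Estimates}

We prove Lemma \ref{typ}, taking the three properties in turn.

\smallskip
\emph{Property (G1).} The Gaussian fields $F_\xi$ and $N_\Pi$ are stationary on
$\R^4$. Since $b^{(m)}$ has bounded variation,
$\E|N_\Pi({\bf x})-N_\Pi({\bf x}')|^2\le C\|\Pi\|^2|{\bf x}-{\bf x}'|$. By
Kolmogorov's criterion, $N_\Pi$ is almost surely locally in $C^{2/5}$. Thus
$\xi\in\cW$, and the same argument applies to $\xi_\pm$. By Fernique's theorem,
the norms in (G1), taken over a ball of fixed radius, have Gaussian tails. It
suffices to consider a basis of polynomials and $CK^4$ balls. Hence (G1) fails
with probability at most $CK^4e^{-cK^2}$. We also obtain $\E\|\xi\|_*^2\le CK^4$
and $\E\max_\cC|\na F_\xi|\le C\sqrt{\log K}$.

\smallskip
\emph{Property (G2).} Let $\Sigma$ be the supremum over all paths of the
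integral in (G2). Then $\E\,\Sigma\le CK\sqrt{\log K}$. Moreover, $\Sigma$ is
the supremum of the centered Gaussian variables
$\int_0^{4K}\operatorname{tr}[O(t)\na F_\xi(t,x(t))]\,dt$, where the matrices
$O(t)$ range over the unit ball of the dual norm. By (\ref{cap}), their
variances do not exceed
\[
C\int_0^{4K}\!\!\int_0^{4K}\frac{dt\,ds}{1+|t-s|}\le CK\log K .
\]
The Gaussian concentration inequality for suprema gives
$\PP(\Sigma>K\log K)\le e^{-cK\log K}$.

\smallskip
\emph{Property (G3).} Fix $\de\le\Lam^{-1}$ and a $\de$-configuration. Put
$\vartheta_j=t_j-\om\cdot x_j$ and $\mu_j=\lambda_j(1-\om\cdot v_j)\ge0$. By
(\ref{jumps}), the sum in (G3) equals $-\Xi_1(s)-\Xi_2(s)$, where
\[
\Xi_1(s)=\sum_{i,j}\kappa_i\big\langle\xi,\Pi_j\,
{\bf1}\{0<\theta-\vartheta_j-s_i<s\mu_j\}\big\rangle,\qquad
\Xi_2(s)=\int_0^s\sum_j\big\langle\xi,\Pi_j\mu_j\,
k(\theta-\vartheta_j-s'\mu_j)\big\rangle\,ds' .
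\]
The integrand of $\Xi_2$ is Gaussian with variance at most $C\de^{-1/25}$.
Jensen's inequality, applied to its average over $[0,\de]$, gives
\[
\PP\big(\max_{[0,\de]}|\Xi_2|>\de^{3/5}\big)\le C\exp(-c\de^{-4/5+1/25}).
\]
The term of $\Xi_1$ with $(i,j)=(J,1)$ is a Brownian motion in $s$. Its variance
per unit time is $\beta^{-1}\kappa_J^2\int\Pi_1^2\mu_1\,d\om$, which is at least
$c$ by compactness. For $s\le\de$, each strip occurring in $\Xi_1$ has width at
most $2\de^{99/100}$ in $\theta$. For every $\om$, the strip $(J,1)$ begins at
least $\de^{1/2}$ to the right of the beginning of any other strip. So it is
disjoint from them, and this Brownian motion is independent of the other terms
of $\Xi_1$.

Condition on those terms, and take $\lfloor\de^{-1/5}\rfloor$ consecutive
intervals of length $\de^{6/5}$ in $[0,\de]$. The increments of $\Xi_1$ over
them are independent Gaussian variables with variance at least $c\de^{6/5}$.
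Each exceeds $6\de^{3/5}$ in absolute value with probability at least $c$. Hence
$\PP(\max|\Xi_1|\le3\de^{3/5})\le C\exp(-c\de^{-1/5})$, and therefore
\begin{equation}\label{ball}
\PP\big(\max_{[0,\de]}|\Xi_1+\Xi_2|\le2\de^{3/5}\big)\le C\exp(-c\de^{-1/5}).
\end{equation}

The $\de$-configurations lie in a space of fixed finite dimension, and their set
contains a $\de^2$-net with at most $\de^{-C}$ elements. If (G1) holds, passing
to the nearest element of the net changes the sum in (G3) by at most
$CK\de^{4/5-1/100}\le\de^{3/5}$. Sum (\ref{ball}) over the net and over the
dyadic $\de\le\Lam^{-1}$. We find that the probability that (G1) holds and (G3)
fails is at most $C\exp(-c\Lam^{1/5})$. For large $K$, the three exceptional
probabilities add up to less than $e^{-K}$.\hfill$\Box$

\end{document}
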